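\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Bochner type estimates for the full curvature tensor]{Bochner type estimates for the full curvature tensor\\ under Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A lower bound on the Ricci curvature says nothing about the Weyl tensor at a given point. We show that it does control the Weyl tensor on average: on a noncollapsed unit ball with $\Ric\ge-(n-1)g$, the full curvature tensor is a priori bounded in $L^p$ for every $p<1$. No such bound holds for $p>1$. As a consequence, a manifold with $\Ric\ge(n-1)g$ and almost maximal volume has curvature tensor $L^p$-close to that of the sphere. In dimension four we also prove a sharp weak $L^{1/2}$ estimate for K\"ahler--Einstein and half conformally flat Einstein metrics, with no assumption on volume, topology or energy. The proofs use Bochner's formula twice.
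\end{abstract}

\maketitle

\begin{center}
\textbf{AMS subject classification: 53C20, 53C21, 53C25, 53C26}
\end{center}

\section{Introduction}

A complete Riemannian manifold $(M,g)$ of dimension $n$ has \emph{Ricci curvature bounded from below} if, after scaling,
\begin{equation}\label{lower}
\Ric\ \ge\ -(n-1)\,g ,
\end{equation}
and a unit ball is \emph{noncollapsed} if its volume satisfies $|B_1(o)|\ge v$ for a fixed $v>0$. When $n\ge4$, the curvature tensor $\Rm$ contains a part, the Weyl tensor $W$, that does not appear in \eqref{lower}. The known a priori bounds for $\Rm$ all use more than \eqref{lower}. Petrunin \cite{Pet} obtained an $L^1$ bound from a lower bound on the sectional curvature. For noncollapsed balls with a \emph{two-sided} Ricci bound, Cheeger and Naber \cite{CN15} proved
$$
\fint_{B_1(o)}|\Rm|^p\ \le\ C(n,v,p)
$$
for $p<2$, and Jiang and Naber \cite{JN} reached $p=2$. For collapsed Einstein four-manifolds there is the theory of Cheeger and Tian \cite{CT}, refined in the hyperk\"ahler case by Sun and Zhang \cite{SZ}, which starts from a bound on the energy $\int|\Rm|^2$.

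Our purpose is to decide whether an integral bound for $\Rm$ survives when the upper Ricci bound is dropped, and then, in dimension four, when noncollapsing is dropped. The first question is the counterpart, for the full curvature tensor, of Yau's problem on the integral of the scalar curvature \cite{Yau,Nab}. It also arises on limit spaces, where Gigli \cite{Gig} has defined a distributional Riemann tensor, with no estimate of its size.

Our method has an analogue in the work of Catino and Mastrolia \cite{CM}. They regard the Weyl tensor of an Einstein metric as the solution of a semilinear equation and feed it back into Bochner's formula, which gains one derivative. In dimension four they handle the new terms through the quaternionic structure of $\Lambda^\pm$. Under \eqref{lower} there is no useful equation for $W$, but a similar scheme can be started two derivatives lower. If $u_1,\dots,u_n$ are harmonic, Bochner's formula is a Poisson equation for $E_{ab}=\langle\nabla u_a,\nabla u_b\rangle$:
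$$
\tfrac12\Delta E_{ab}=\langle\nabla^2u_a,\nabla^2u_b\rangle+\Ric(\nabla u_a,\nabla u_b).
$$
A second use of Bochner's formula, now on $E_{ab}$, estimates $\nabla^2E_{ab}$, and these Hessians determine $\Rm$. This leads to our main result.

\begin{theorem}\label{main}
Let $(M^n,g)$ be complete, with $\Ric\ge-(n-1)g$ and $|B_1(o)|\ge v>0$. Then, for every $p\in(0,1)$,
$$
\fint_{B_1(o)}|\Rm|^p\ \le\ C(n,v,p).
$$
\end{theorem}

The statement is false for every $p>1$ and, when $n\ge3$, it is false without the volume assumption (Remark \ref{rem-sharp}). To our knowledge, no bound of this kind was available for $n\ge 4$ and any $p>0$. For the Ricci tensor alone one Bochner formula suffices, and we regard that case as known; see \cite{Nab} for this circle of problems.

By scaling, we obtain quadratic decay of the curvature on average.

\begin{cor}\label{cor-decay}
Let $(M^n,g)$ be complete, with $\Ric\ge0$ and $|B_r(o)|\ge vr^n$ for all $r>0$. Then, for every $p\in(0,1)$ and $r>0$,
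$$
\fint_{B_r(o)}|\Rm|^p\ \le\ C(n,v,p)\,r^{-2p}.
$$
\end{cor}

Colding's volume stability theorem \cite{Col96} also improves, from the distance function to the curvature tensor. Let $\Rm_1$ be the algebraic curvature tensor of constant sectional curvature one with respect to $g$.

\begin{cor}\label{cor-sphere}
For all $p\in(0,1)$ and $\eps>0$ there is $\delta=\delta(n,p,\eps)>0$ such that every closed manifold with $\Ric\ge(n-1)g$ and $|M|\ge(1-\delta)|\mathbb S^n|$ satisfies
$$
\int_M|\Rm-\Rm_1|^p\ \le\ \eps .
$$
\end{cor}

Finally, in dimension four the algebra of $\Lambda^\pm$ allows a single vector field to replace the $n$ coordinate functions. Such a field exists no matter how collapsed the manifold is.

\begin{theorem}\label{four}
There is a universal constant $C$ with the following property. Let $(M^4,g)$ be complete and oriented, let $0<r\le\diam M$, and suppose that $|\Ric|+|W^+|\le r^{-2}$. Then, for all $o\in M$ and $t>0$,
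$$
\big|\{x\in B_r(o):\ |\Rm|(x)>t\,r^{-2}\}\big|\ \le\ C\,t^{-1/2}\,|B_r(o)| .
$$
The exponent $1/2$ cannot be increased, even for hyperk\"ahler metrics.
\end{theorem}

This applies to K\"ahler--Einstein surfaces and to half conformally flat Einstein metrics. On a complete noncompact hyperk\"ahler four-manifold it holds at all scales. So the curvature of \emph{every} such manifold decays quadratically in measure, including the examples of infinite topological type of \cite{AKL}.

Two questions are left open: we do not reach the endpoint $p=1$ in Theorem \ref{main}, and we do not know whether Theorem \ref{four} holds for Einstein metrics with no bound on either half of $W$.

The material is arranged as follows.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Definitions and notation}\label{sec-def}

Manifolds are smooth, connected, complete and without boundary. We set
$$
R(Y,Z)=\nabla_Y\nabla_Z-\nabla_Z\nabla_Y-\nabla_{[Y,Z]},\qquad K(X,Y)=\langle R(Y,X)X,Y\rangle ,
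$$
so that $K(X,Y)$ is the sectional curvature when $X,Y$ are orthonormal. On functions, $\Delta=\operatorname{tr}\nabla^2$. The volume of a set $A$ is $|A|$, averages are denoted by $\fint$, and $\omega_n$ is the volume of the Euclidean unit ball. We write $B_r$ for concentric balls when the center is understood. Unless stated otherwise, $C$ is a constant depending only on $n$, and $C_p$ one depending only on $n$ and $p$.

Assume \eqref{lower}. For balls of bounded radius we freely use the Bishop--Gromov inequality, the resulting doubling property, and the Poincar\'e inequality \cite{Bus}
\begin{equation}\label{poincare}
\fint_{B_r}\Big|f-\fint_{B_r}f\Big|\ \le\ Cr\Big(\fint_{B_r}|\nabla f|^2\Big)^{1/2}.
\end{equation}
By \cite[Theorem 6.33]{CC96}, for $1\le\rho\le4$ there is a cutoff function
\begin{equation}\label{cutoff}
\phi\in C^\infty_c(B_{2\rho}),\qquad 0\le\phi\le1,\qquad \phi=1\ \text{on } B_{3\rho/2},\qquad |\nabla\phi|+|\Delta\phi|\le C .
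\end{equation}
None of these facts needs a lower volume bound.

For a map $u=(u_1,\dots,u_n)$ we denote by $E$ the matrix with entries $E_{ab}=\langle\nabla u_a,\nabla u_b\rangle$. Given $\delta\in(0,1)$, we call a pair $(x,r)$ \emph{$\delta$-Euclidean} if
$$
0<r\le\delta^2\qquad\text{and}\qquad |B_{r/\delta}(x)|\ge(1-\delta)\,\omega_n\,(r/\delta)^n .
$$
The following is the standard existence theorem for harmonic splitting maps.

\begin{theorem}[\cite{Col97,CC96}]\label{split}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ such that the following holds. If \eqref{lower} is satisfied and $(x,r)$ is $\delta$-Euclidean, then, in the rescaled metric $r^{-2}g$, the Ricci curvature is at least $-\eps$ and there is a harmonic map $u:B_4(x)\to\R^n$ with
\begin{equation}\label{eq-split}
|\nabla u|\le C,\qquad \fint_{B_4(x)}\big(|E-I|+|\nabla^2u|^2\big)\le\eps .
\end{equation}
\end{theorem}

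A ball $B_s(x)$ is \emph{$(n-1,\eps)$-symmetric} if it is $\eps s$-close, in the Gromov--Hausdorff sense, to the ball of radius $s$ about a vertex of a metric cone $\R^{n-1}\times C(Z)$. Let $S_{\eps,r}$ be the set of points $x$ such that no ball $B_s(x)$ with $r\le s<1$ is $(n-1,\eps)$-symmetric.

\begin{theorem}[{\cite[Theorem 1.7]{CJN}}]\label{strata}
If \eqref{lower} holds and $|B_1(o)|\ge v$, then for $0<r<1$ the $r$-neighborhood of $S_{\eps,r}$ meets $B_1(o)$ in a set of volume at most $C(n,v,\eps)\,r^2$.
\end{theorem}

The earlier bound $Cr^{2-\eta}$ of \cite{CN13}, with $\eta>0$ arbitrary, would serve us equally well. We also need two facts on noncollapsed limits of manifolds satisfying \eqref{lower}: volumes of balls converge \cite{Col97,CC97}, and a tangent cone that splits off $\R^{n-1}$ is isometric to $\R^n$ \cite{CC97}.

\section{Some algebraic formulas for the curvature tensor}

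Here we express the curvature through derivatives of quantities that contain no curvature. The formulas hold on every Riemannian manifold.

\subsection{General dimension}
The first one is an invariant version of the classical expression of $\Rm$ in terms of second derivatives of the inverse metric; compare \cite{Gig}.

\begin{lemma}\label{lem-sec}
Let $u,v$ be smooth functions, $X=\nabla u$, $Y=\nabla v$, and let $H_u,H_v$ be their Hessians, viewed as endomorphisms. Then
\begin{align*}
K(X,Y)={}&\tfrac12\big(\nabla^2|X|^2\big)(Y,Y)+\tfrac12\big(\nabla^2|Y|^2\big)(X,X)-\big(\nabla^2\langle X,Y\rangle\big)(X,Y)\\
&-|H_uY|^2-|H_vX|^2+\langle H_uX,H_vY\rangle+\langle H_uY,H_vX\rangle .
\end{align*}
\end{lemma}

\begin{proof}
Put $\nabla^3u(Z,T,U)=(\nabla_Z\nabla^2u)(T,U)$, which is symmetric in $T,U$. Differentiating twice gives
\begin{align*}
\tfrac12\big(\nabla^2|X|^2\big)(Y,Y)&=\nabla^3u(Y,X,Y)+|H_uY|^2,\\
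\tfrac12\big(\nabla^2|Y|^2\big)(X,X)&=\nabla^3v(X,X,Y)+|H_vX|^2,\\
\big(\nabla^2\langle X,Y\rangle\big)(X,Y)&=\nabla^3u(X,Y,Y)+\nabla^3v(X,X,Y)+\langle H_uX,H_vY\rangle+\langle H_uY,H_vX\rangle .
\end{align*}
Subtract the third line from the sum of the first two. The third derivatives of $v$ cancel, and those of $u$ give $\nabla^3u(Y,X,Y)-\nabla^3u(X,Y,Y)=\langle R(Y,X)X,Y\rangle$.
\end{proof}

\begin{cor}\label{cor-point}
Let $u$ be a smooth map into $\R^n$. At every point where $|E-I|\le\frac12$,
$$
|\Rm|\ \le\ C\big(|\nabla^2E|+|\nabla^2u|^2\big).
$$
\end{cor}

\begin{proof}
At such a point every unit vector is the gradient of a function $\sum\alpha_au_a$, with constant coefficients satisfying $|\alpha|^2\le2$. Lemma \ref{lem-sec}, applied to two such functions, bounds all the sectional curvatures.
\end{proof}

\subsection{Dimension four}
On an oriented four-manifold we have $\Lambda^2=\Lambda^+\oplus\Lambda^-$. We identify two-forms with skew endomorphisms and normalize $|e_1\wedge e_2|=1$. The curvature operator is $W^-+\mathcal R'$, where $W^-$ maps $\Lambda^-$ to itself and vanishes on $\Lambda^+$, and
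$$
|\mathcal R'|\le C\kappa,\qquad \kappa:=|\Ric|+|W^+| .
$$
The curvature of the bundle $\Lambda^+$ involves only $\mathcal R'$, so it too is bounded by $C\kappa$. For forms with values in $\Lambda^+$, we write $d$ for the exterior covariant derivative and $d^*$ for its adjoint.

As in \cite{Der,CM}, we use the quaternionic structure: an element of $\Lambda^\pm$ of norm $\sqrt2$ is an orthogonal complex structure. Hence $|\beta X|^2=\frac12|\beta|^2|X|^2$ for $\beta\in\Lambda^-$ and any vector $X$. Moreover $\beta X\perp X$, and the self-dual part of a decomposable two-form carries half of its squared norm. Therefore
\begin{equation}\label{quat}
\big|(X\wedge\beta X)^+\big|=\tfrac12\,|X|^2\,|\beta|\qquad\text{for all }\beta\in\Lambda^- .
\end{equation}

\begin{lemma}\label{lem-four}
Let $X$ be a smooth vector field on an oriented four-manifold, and define a $\Lambda^+$-valued one-form by $a(Y)=(X\wedge\nabla_YX)^+$. Then
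\begin{align*}
|(da)^+|&\le C\big(|\nabla X|^2+\kappa|X|^2\big),\\
|X|^2|W^-|&\le C\big(|da|+|\nabla X|^2+\kappa|X|^2\big),
\end{align*}
where $(da)^+$ is the self-dual part of the two-form $da$.
\end{lemma}

\begin{proof}
The projection onto $\Lambda^+$ is parallel, so
$$
da(Y,Z)=2(\nabla_YX\wedge\nabla_ZX)^++\big(X\wedge R(Y,Z)X\big)^+ .
$$
Thus, up to sign and to an error bounded by $C(|\nabla X|^2+\kappa|X|^2)$, the form $da$ is
$$
\sigma\in\Lambda^2\ \longmapsto\ \big(X\wedge (W^-\sigma)X\big)^+ .
$$
This two-form vanishes on $\Lambda^+$, so it is anti-self-dual. By \eqref{quat} its norm is $\frac12|X|^2|W^-|$. Both inequalities follow.
\end{proof}

\section{The classical Bochner formula and its local versions}

For smooth functions $u,v$, Bochner's formula reads
\begin{equation}\label{bochner}
\tfrac12\Delta\langle\nabla u,\nabla v\rangle=\langle\nabla^2u,\nabla^2v\rangle+\Ric(\nabla u,\nabla v)+\tfrac12\langle\nabla\Delta u,\nabla v\rangle+\tfrac12\langle\nabla u,\nabla\Delta v\rangle .
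\end{equation}
We recall three consequences, with proofs. The first says that $E$ solves a Poisson equation with integrable right-hand side.

\begin{lemma}\label{lem-L1}
Let $0<\eps\le1$ and $\Ric\ge-\eps g$. If $u:B_4\to\R^n$ is harmonic and satisfies \eqref{eq-split}, then
$$
\int_{B_2}\big(|\Delta E|+|\nabla E|^2\big)\ \le\ C\eps\,|B_1| .
$$
\end{lemma}

\begin{proof}
The bound on $\nabla E$ follows from $|\nabla E|\le C|\nabla^2u|$. Put $P=\Ric+\eps g\ge0$ and $q=\sum_aP(\nabla u_a,\nabla u_a)$. Since $|P(\nabla u_a,\nabla u_b)|\le q$, formula \eqref{bochner} gives
$$
|\Delta E|\le C\big(|\nabla^2u|^2+q+\eps\big),\qquad |\nabla^2u|^2+q\le\tfrac12\Delta(\operatorname{tr}E-n)+C\eps .
$$
Multiply the second inequality by the cutoff \eqref{cutoff} with $\rho=2$, and move the Laplacian onto $\phi$. By \eqref{eq-split} and doubling, $\int\phi\,(|\nabla^2u|^2+q)\le C\eps|B_1|$.
\end{proof}

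\begin{lemma}\label{lem-L2}
Assume \eqref{lower} and let $1\le\rho\le4$. Every $f\in W^{2,2}_{\rm loc}(B_{2\rho})$ satisfies
$$
\int_{B_\rho}|\nabla^2f|^2\ \le\ C\int_{B_{3\rho/2}}\big(|\Delta f|^2+|\nabla f|^2\big).
$$
\end{lemma}

\begin{proof}
By density we may assume that $f$ is smooth. Let $\chi$ be a cutoff with compact support in $B_{3\rho/2}$, equal to $1$ on $B_\rho$, with $0\le\chi\le1$ and $|\nabla\chi|\le4$. Multiplying \eqref{bochner} by $\chi^2$ and integrating by parts, we get
$$
\int\chi^2|\nabla^2f|^2=\int\Big(\chi^2(\Delta f)^2-\chi^2\Ric(\nabla f,\nabla f)+2\chi\,\Delta f\,\langle\nabla\chi,\nabla f\rangle-2\chi\,\nabla^2f(\nabla\chi,\nabla f)\Big).
$$
Young's inequality finishes the proof.
\end{proof}

In dimension four there is an analogous estimate in which the Laplacian is replaced by half of the exterior derivative.

\begin{lemma}\label{lem-half}
Let $(M^4,g)$ be oriented, with $|\Ric|+|W^+|\le1$. Every $\Lambda^+$-valued one-form $b\in W^{1,2}_{\rm loc}(B_2)$ satisfies
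$$
\int_{B_1}|db|^2\ \le\ C\int_{B_{3/2}}\big(|(db)^+|^2+|b|^2\big).
$$
\end{lemma}

\begin{proof}
Again we may take $b$ smooth. Let $F$ be the curvature of $\Lambda^+$, so that $|F|\le C$. We have
$$
d\langle b\wedge db\rangle=\big(|(db)^+|^2-|(db)^-|^2\big)\,dV-\langle b\wedge F\wedge b\rangle .
$$
With $\chi$ as in the previous proof, Stokes' theorem gives
$$
\int\chi^2|db|^2\le2\int\chi^2|(db)^+|^2+C\int\chi|\nabla\chi|\,|b|\,|db|+C\int\chi^2|b|^2 ,
$$
and the middle term is absorbed by Young's inequality.
\end{proof}

\section{Second order Bochner type estimates}

We would like to apply Lemma \ref{lem-L2} to $E$, and Lemma \ref{lem-half} to the form $a$ of Lemma \ref{lem-four}. However, $\Delta E$ and $(da)^+$ are controlled only in $L^1$. We therefore modify $E$ and $a$ on a set of small volume, so that these data become bounded.

The modification is a Calder\'on--Zygmund decomposition produced by an obstacle problem. For functions this is partial balayage \cite{GS}. Its use for weak type estimates is not our idea: we know it from the work of Ouyang, Spector and Stockdale on Riesz transforms \cite{OSS}. Calder\'on--Zygmund inequalities for the Hessian under \eqref{lower} were obtained by heat kernel methods in \cite{CCT}. We prove the version that we need.

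\begin{lemma}\label{lem-obst}
Assume \eqref{lower}, let $1\le\rho\le4$ and put $B=B_{2\rho}$. Let $U,V$ be Euclidean vector bundles, $V$ with a metric connection, and let $D:\Gamma(V)\to\Gamma(U)$ be a first order operator with
$$
D^*D=\nabla^*\nabla+Q,
$$
where $Q$ is an endomorphism and $|Q|\le k$. Suppose that $a\in L^2(B;U)$ and $m\ge0$ satisfy
\begin{equation}\label{mass}
\Big|\int\langle a,D\psi\rangle\Big|\le m\,\sup|\psi|\qquad\text{for all }\psi\in C_c^\infty(B;V).
\end{equation}
Then for every $t>0$ there is $w\in W^{1,2}_0(B;V)$ such that $b=a-Dw$ satisfies $\|b\|_{L^2}\le\|a\|_{L^2}$, $D^*b\in L^\infty$, and
$$
t^2\,\big|B_{3\rho/2}\cap\{w\ne0\}\big|\ \le\ \int_{B_{3\rho/2}}|D^*b|^2\ \le\ tm+C(n,k)\,\|a\|_{L^2}^2 .
$$
\end{lemma}

\begin{proof}
For $0<\tau\le1$, consider on $W^{1,2}_0(B;V)$ the convex functional
$$
J_\tau(w)=\frac12\int|a-Dw|^2+t\int\Big(\sqrt{|w|^2+\tau^2}-\tau\Big).
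$$
If $J_\tau(w)\le J_\tau(0)$, then
\begin{equation}\label{apriori}
\|a-Dw\|_{L^2}\le\|a\|_{L^2},\qquad t\,\|w\|_{L^1}\le\tfrac12\|a\|_{L^2}^2+t\tau|B| .
\end{equation}
We also have $\|\nabla w\|_{L^2}^2\le\|Dw\|_{L^2}^2+k\|w\|_{L^2}^2$. By Rellich's theorem, for every $\eta>0$ there is $c_\eta$ with $\|w\|_{L^2}\le\eta\|\nabla w\|_{L^2}+c_\eta\|w\|_{L^1}$. Hence the set $\{J_\tau\le J_\tau(0)\}$ is bounded in $W^{1,2}_0$, uniformly in $\tau$. This bound depends on the manifold, but it is used only to extract weak limits. In particular $J_\tau$ has a minimizer $w_\tau$.

Put $h=\sqrt{|w_\tau|^2+\tau^2}$ and $\xi_\tau=t\,w_\tau/h$. The Euler--Lagrange equation is
\begin{equation}\label{EL}
\int\langle a-Dw_\tau,D\psi\rangle=\int\langle\xi_\tau,\psi\rangle\qquad\text{for all }\psi\in W^{1,2}_0(B;V).
\end{equation}
We test it with $\psi=\phi\,w_\tau/h$, where $\phi$ is the cutoff \eqref{cutoff}. By mollification, \eqref{mass} extends to bounded $W^{1,2}$ sections with compact support, so $\int\langle a,D\psi\rangle\le m$. Since $|\nabla h|\le|\nabla w_\tau|$,
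$$
\langle\nabla w_\tau,\nabla\psi\rangle=\langle\nabla h,\nabla\phi\rangle+\frac{\phi}{h}\big(|\nabla w_\tau|^2-|\nabla h|^2\big)\ \ge\ \langle\nabla h,\nabla\phi\rangle .
$$
Using $0\le h-\tau\le|w_\tau|$, we deduce
$$
-\int\langle Dw_\tau,D\psi\rangle\ \le\ \int(h-\tau)\Delta\phi+k\int|w_\tau|\ \le\ C(n,k)\,\|w_\tau\|_{L^1}.
$$
The right-hand side of \eqref{EL} equals $t^{-1}\int\phi|\xi_\tau|^2$. With \eqref{apriori}, this yields
\begin{equation}\label{xi}
\int\phi\,|\xi_\tau|^2\ \le\ tm+C(n,k)\big(\|a\|_{L^2}^2+t\tau|B|\big).
\end{equation}

Along a sequence $\tau\to0$, the sections $w_\tau$ converge to some $w$ weakly in $W^{1,2}_0$ and almost everywhere, and $\xi_\tau$ converges weakly in $L^2$ to some $\xi$ with $|\xi|\le t$. By \eqref{EL} we have $\xi=D^*b$, and $|\xi|=t$ almost everywhere on $\{w\ne0\}$. The estimates follow from \eqref{apriori}, \eqref{xi} and lower semicontinuity.
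\end{proof}

We shall use the fact that the gradient of a Sobolev section vanishes almost everywhere on its zero set. Applying it twice, a $W^{2,2}_{\rm loc}$ section has vanishing first and second derivatives almost everywhere on its zero set.

\begin{proposition}\label{prop-scalar}
Assume \eqref{lower} and let $1\le\rho\le4$. Let $f\in W^{1,2}(B_{2\rho})$ satisfy $|\int\langle\nabla f,\nabla\psi\rangle|\le m\sup|\psi|$ for all $\psi\in C_c^\infty(B_{2\rho})$. Then for every $t>0$ there is $f_t\in W^{2,2}_{\rm loc}(B_{2\rho})$ such that
\begin{equation}\label{trunc}
t^2\,\big|B_\rho\cap\{f_t\ne f\}\big|+\int_{B_\rho}|\nabla^2f_t|^2\ \le\ C\Big(tm+\int_{B_{2\rho}}|\nabla f|^2\Big).
\end{equation}
In particular, if $f$ is smooth,
\begin{equation}\label{weak}
\big|B_\rho\cap\{|\nabla^2f|>t\}\big|\ \le\ \frac Ct\int_{B_{2\rho}}|\Delta f|+\frac C{t^2}\int_{B_{2\rho}}|\nabla f|^2 .
\end{equation}
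\end{proposition}

\begin{proof}
Apply Lemma \ref{lem-obst} with $D=\nabla$ acting on functions and $a=\nabla f$. Set $f_t=f-w$. Then $\Delta f_t=-D^*b$ is bounded, so $f_t\in W^{2,2}_{\rm loc}$, and Lemma \ref{lem-L2} gives \eqref{trunc}. If $f$ is smooth, we can take $m=\int|\Delta f|$, and $\nabla^2f=\nabla^2f_t$ almost everywhere on $\{f_t=f\}$. Chebyshev's inequality then gives \eqref{weak}.
\end{proof}

In dimension four, the same argument bounds $W^-$ by the energy of an arbitrary vector field.

\begin{proposition}\label{prop-vector}
Let $(M^4,g)$ be oriented, with $|\Ric|+|W^+|\le1$. Let $X$ be a vector field of class $W^{1,2}$ near $\overline{B_2}$, with $|X|\le1$. Then, for $t\ge1$,
$$
\big|B_1\cap\{|X|^2|W^-|>t\}\big|\ \le\ \frac Ct\int_{B_2}\big(1+|\nabla X|^2\big).
$$
\end{proposition}

\begin{proof}
By mollification and Fatou's lemma we may assume that $X$ is smooth. Let $N$ be the integral on the right-hand side, and let $a$ be the form of Lemma \ref{lem-four}. Then
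$$
\|a\|_{L^2(B_2)}^2+\|(da)^+\|_{L^1(B_2)}\le CN .
$$
Let $V=\Lambda^+\otimes\Lambda^+$, viewed as the bundle of $\Lambda^+$-valued self-dual two-forms, and let $D=\sqrt2\,d^*$. Then $D^*b=\sqrt2\,(db)^+$ and
$$
D^*Dw=2(dd^*w)^+=(dd^*+d^*d)w=\nabla^*\nabla w+Qw .
$$
In this Weitzenb\"ock formula, $Q$ involves only the scalar curvature, $W^+$ and the curvature of the coefficient bundle $\Lambda^+$. It does not contain $W^-$, and so $|Q|\le C$.

Apply Lemma \ref{lem-obst} with $\rho=1$ and $m=CN$. Since $D^*Dw=D^*a-D^*b$ is locally bounded, $w\in W^{2,2}_{\rm loc}$. Hence $b\in W^{1,2}_{\rm loc}$, and $db=da$ almost everywhere on $\{w=0\}$. By Lemmas \ref{lem-obst} and \ref{lem-half},
$$
\big|B_1\cap\{|da|>t\}\big|\ \le\ \big|B_1\cap\{w\ne0\}\big|+\frac1{t^2}\int_{B_1}|db|^2\ \le\ \frac{C(tN+N)}{t^2}\ \le\ \frac{CN}t .
$$
The second inequality in Lemma \ref{lem-four}, together with Chebyshev's inequality for $1+|\nabla X|^2$, gives the result.
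\end{proof}

\section{The integral curvature bound: proof of Theorem \ref{main}}

Throughout this section we assume \eqref{lower} and fix $p\in(0,1)$. We first treat balls of almost Euclidean volume. On such a ball, Corollary \ref{cor-point} applies only where $E$ is close to the identity. We cover the remaining set by smaller balls and absorb their contribution. The telescoping argument used for this is familiar from Cheeger--Colding theory.

\begin{proposition}\label{prop-reg}
For every $\eta>0$ there is $\delta'=\delta'(n,p,\eta)>0$ such that every $\delta'$-Euclidean pair $(x,r)$ satisfies
$$
r^{2p}\fint_{B_r(x)}|\Rm|^p\ \le\ \eta .
$$
\end{proposition}

\begin{proof}
Let $\eps\in(0,1)$ be a small number, to be chosen in terms of $n,p,\eta$, and let $\delta$ be given by Theorem \ref{split}. Call $(y,s)$ \emph{admissible} if $s>0$ and $d(x,y)+2s\le2r$.

If $\delta'\le\delta$ is small enough, every admissible pair is $\delta$-Euclidean. Indeed, put $L=r/\delta'\le\delta'$. The ball $B_L(y)$ contains $B_{L-2r}(x)$. By Bishop--Gromov at $x$, its volume is at least $(1-o(1))\omega_nL^n$ as $\delta'\to0$. By Bishop--Gromov at $y$, the same holds for all smaller radii, in particular for $s/\delta$.

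Define
$$
A=\sup\Big\{s^{2p}\fint_{B_s(y)}|\Rm|^p:\ (y,s)\text{ admissible}\Big\}.
$$
This is finite, because $\Rm$ is bounded on $B_{2r}(x)$. Fix an admissible pair, rescale the metric so that $s=1$, and write $B_\rho=B_\rho(y)$. Let $u$ be the harmonic map of Theorem \ref{split}.

By Lemma \ref{lem-L1} and \eqref{weak},
$$
\big|B_1\cap\{|\nabla^2E|>t\}\big|\le C\eps\,(t^{-1}+t^{-2})\,|B_1|\qquad\text{for all }t>0 .
$$
We use this for $t\ge\sqrt\eps$, and the trivial bound $|B_1|$ for smaller $t$. Since $p<1$, integration against $pt^{p-1}dt$ gives $\fint_{B_1}|\nabla^2E|^p\le C_p\eps^{p/2}$. By H\"older's inequality, $\fint_{B_1}|\nabla^2u|^{2p}\le C\eps^p$. So Corollary \ref{cor-point} yields
\begin{equation}\label{good}
\int_{B_1\cap\{|E-I|\le1/2\}}|\Rm|^p\ \le\ C_p\,\eps^{p/2}\,|B_1| .
\end{equation}

Next, let $Z$ be the set of points $z\in B_1$ for which there is $\rho\le\frac1{10}$ with
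\begin{equation}\label{stop}
\fint_{B_\rho(z)}|\nabla^2u|^2>\sqrt\eps\,\rho^{-2p}.
\end{equation}
If $z\in B_1\setminus Z$, then \eqref{poincare} and doubling show that, for all $\rho\le\frac1{10}$,
$$
\Big|\fint_{B_{\rho/2}(z)}E-\fint_{B_\rho(z)}E\Big|\le C\eps^{1/4}\rho^{1-p}.
$$
As $p<1$, these bounds are summable over $\rho=2^{-j}/10$. By \eqref{eq-split}, the average of $E$ on $B_{1/10}(z)$ is within $C\eps$ of $I$. Hence $|E(z)-I|\le C_p\eps^{1/4}\le\frac12$ if $\eps$ is small. Thus \eqref{good} controls the integral over $B_1\setminus Z$.

By Vitali's lemma, there are disjoint balls $B_{\rho_i}(z_i)$ satisfying \eqref{stop}, with $z_i\in B_1$ and $\rho_i\le\frac1{10}$, such that the balls $B_{5\rho_i}(z_i)$ cover $Z$. The pairs $(z_i,5\rho_i)$ are admissible, because $d(y,z_i)+10\rho_i\le2$. Therefore
$$
\int_Z|\Rm|^p\ \le\ CA\sum_i\rho_i^{-2p}\,|B_{\rho_i}(z_i)|\ \le\ \frac{CA}{\sqrt\eps}\int_{B_2}|\nabla^2u|^2\ \le\ C\sqrt\eps\,A\,|B_1| .
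$$
Adding \eqref{good} and taking the supremum over admissible pairs, we obtain
$$
A\le C_p\,\eps^{p/2}+C\sqrt\eps\,A .
$$
So $A\le\eta$ if $\eps$ is small enough. Since $(x,r)$ is admissible, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta'$ be given by Proposition \ref{prop-reg} with $\eta=1$, and put
$$
\Sigma(r)=\{x\in B_1(o):\ (x,r)\text{ is not }\delta'\text{-Euclidean}\}.
$$
In this proof constants may depend on $n,v,p$. We need the following standard consequence of Theorem \ref{strata}.

\begin{lemma}\label{lem-tube}
For $0<r\le1$, the $r$-neighborhood of $\Sigma(r)$ has volume at most $Cr^2$.
\end{lemma}

\begin{proof}
We claim that there are $\eps,\theta\in(0,\frac12)$, depending only on $n,v,\delta'$, with this property: if $x\in B_1(o)$ and $B_s(x)$ is $(n-1,\eps)$-symmetric for some $s<1$, then $(x,r)$ is $\delta'$-Euclidean for all $r\le\theta s$.

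Otherwise there are counterexamples $(M_j,x_j,s_j,r_j)$ with $\eps_j\to0$ and $r_j/s_j\to0$. Rescale so that the symmetric balls have radius one. The bound \eqref{lower} persists, and by Bishop--Gromov the unit balls remain noncollapsed. A subsequence converges to a noncollapsed limit space whose unit ball is the unit ball about a vertex of a cone $\R^{n-1}\times C(Z)$. This cone is the tangent cone at the base point, so it is $\R^n$.

By volume convergence, $|B_\rho(x_j)|\to\omega_n\rho^n$ for each fixed $\rho<1$. Choose $\rho$ small in terms of $n$ and $\delta'$. For large $j$, Bishop--Gromov then gives $|B_\sigma(x_j)|\ge(1-\delta')\omega_n\sigma^n$ for all $\sigma\le\rho$. Since $r_j/s_j\to0$, the original pairs $(x_j,r_j)$ are $\delta'$-Euclidean for large $j$. This contradiction proves the claim.

It follows that $\Sigma(r)\subset S_{\eps,r/\theta}$ for $r<\theta$. Cover $B_1(o)$ by a bounded number of balls of radius $\frac12$ with centers in $B_1(o)$, and apply Theorem \ref{strata} to the concentric unit balls. This proves the lemma for $r<\theta$. For $r\ge\theta$ it follows from $|B_2(o)|\le C$.
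\end{proof}

Let $r_k=2^{-k}$ and $\Omega_k=\Sigma(r_{k-1})\setminus\Sigma(r_k)$ for $k\ge1$. We have $\Sigma(1)=B_1(o)$. As $g$ is smooth, each point lies outside $\Sigma(r_k)$ for large $k$. So the sets $\Omega_k$ cover $B_1(o)$.

Choose a maximal $r_k$-separated subset $\{x_j\}$ of $\Omega_k$. The balls $B_{r_k}(x_j)$ cover $\Omega_k$, have bounded overlap, and lie in the $r_{k-1}$-neighborhood of $\Sigma(r_{k-1})$. Each pair $(x_j,r_k)$ is $\delta'$-Euclidean. By Proposition \ref{prop-reg} and Lemma \ref{lem-tube},
$$
\int_{\Omega_k}|\Rm|^p\ \le\ r_k^{-2p}\sum_j|B_{r_k}(x_j)|\ \le\ C\,r_k^{2-2p}.
$$
Summing over $k$ and dividing by $|B_1(o)|\ge v$, we obtain Theorem \ref{main}.
\end{proof}

\begin{rem}\label{rem-sharp}
Round off the tip of a fixed two-dimensional cone of angle less than $2\pi$ at scale $\sigma$, keeping the curvature nonnegative, and take the product with $\R^{n-2}$. The resulting metrics are uniformly noncollapsed and satisfy $\int_{B_1}|\Rm|^p\ge c\,\sigma^{2-2p}$. So Theorem \ref{main} fails for $p>1$. The product of $\R^{n-2}$ with a small round two-sphere shows that the volume assumption is needed when $n\ge3$.
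\end{rem}

\section{Some consequences}

Corollary \ref{cor-decay} is Theorem \ref{main} for the metric $r^{-2}g$. For Corollary \ref{cor-sphere} we repeat the two uses of Bochner's formula, with eigenfunctions in place of harmonic functions.

\begin{proof}[Proof of Corollary \ref{cor-sphere}]
As $\delta\to0$, the manifold converges to $\mathbb S^n$ in the Gromov--Hausdorff sense \cite{Col96}, and its eigenvalues converge to those of $\mathbb S^n$ \cite{CC00}. By this and Lichnerowicz' estimate, the first $n+1$ nonzero eigenvalues $\lambda_0,\dots,\lambda_n$ lie in $[n,n+\eta]$, where $\eta\to0$ as $\delta\to0$. We assume $\eta\le1$.

Let $f_0,\dots,f_n$ be corresponding orthogonal eigenfunctions, normalized by $\fint f_a^2=\frac1{n+1}$. The usual estimates for eigenfunctions \cite{LY} give $|f_a|+|\nabla f_a|\le C$. Put
$$
F_{ab}=\langle\nabla f_a,\nabla f_b\rangle+f_af_b,\qquad T_a=\nabla^2f_a+f_a\,g,\qquad P=\Ric-(n-1)g\ge0 .
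$$
Then $\nabla F_{ab}=T_a(\nabla f_b)+T_b(\nabla f_a)$, and \eqref{bochner} gives
$$
\tfrac12\Delta F_{ab}=\langle T_a,T_b\rangle+P(\nabla f_a,\nabla f_b)+\Big(\frac{\lambda_a+\lambda_b}2-n\Big)\big(f_af_b-\langle\nabla f_a,\nabla f_b\rangle\big).
$$
Integrating for $a=b$, we find $\fint\big(|T_a|^2+P(\nabla f_a,\nabla f_a)\big)\le C\eta$. Hence
$$
\fint_M\big(|T|^2+|\Delta F|+|\nabla F|^2\big)\le C\eta .
$$
The average of $F$ is within $C\eta$ of $I$, so the Poincar\'e inequality gives $\fint|F-I|^2\le C\eta$. Since $\diam M\le\pi$, we may apply \eqref{weak} with $\rho=4$ and $B_\rho=M$. We conclude that $F-I$, $T$ and $\nabla^2F$ tend to zero in measure as $\delta\to0$.

Consider a point $x$ where $|F-I|\le\frac12$. The vectors $(\nabla f_a,f_a)$ form a basis of $T_xM\oplus\R$ with Gram matrix $F$. Given orthonormal $X,Y\in T_xM$, there are therefore linear combinations $u,v$ of the $f_a$, with bounded coefficients, such that at $x$
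$$
u=v=0,\qquad \nabla u=X,\qquad \nabla v=Y .
$$
At this point $|\nabla^2u|+|\nabla^2v|\le C|T|$, and
$$
\nabla^2(u^2)(Y,Y)=\nabla^2(v^2)(X,X)=0,\qquad \nabla^2(uv)(X,Y)=1 .
$$
The functions $|\nabla u|^2+u^2$, $|\nabla v|^2+v^2$ and $\langle\nabla u,\nabla v\rangle+uv$ are linear combinations of the $F_{ab}$. So Lemma \ref{lem-sec} gives
$$
|K(X,Y)-1|\le C\big(|\nabla^2F|+|T|^2\big).
$$
Thus $\Rm-\Rm_1\to0$ in measure. Finally, fix $q\in(p,1)$. Theorem \ref{main} and a finite covering bound $\int_M|\Rm|^q$ uniformly, and H\"older's inequality gives convergence in $L^p$.
\end{proof}

\section{Curvature estimates in the (anti-)self-dual cases}

In this last section we prove Theorem \ref{four}. In view of Proposition \ref{prop-vector}, we need a vector field that has unit length on a large set and controlled energy. We obtain it from a distance function.

\begin{lemma}\label{lem-field}
Assume \eqref{lower}, and suppose that some point $q$ satisfies $d(o,q)=10$. For every $\lambda\ge1$ there is a vector field $X\in W^{1,2}_{\rm loc}(B_4(o))$ with $|X|\le1$ and
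$$
\big|B_2\cap\{|X|<1\}\big|\le\frac C\lambda\,|B_1|,\qquad \int_{B_2}|\nabla X|^2\le C\lambda\,|B_1| .
$$
\end{lemma}

\begin{proof}
Let $f=d(q,\cdot)$. By Laplacian comparison, $\mu=C\,dV-\Delta f$ is a nonnegative Radon measure on $B_5$ for a suitable $C$. Testing it with a Lipschitz cutoff gives $\mu(B_4)\le C|B_5|\le C|B_1|$. So $f$ satisfies the hypothesis of Proposition \ref{prop-scalar} with $\rho=2$ and $m=C|B_1|$.

Let $f_\lambda$ be the function given by that proposition, and set
$$
X=\frac{\nabla f_\lambda}{\max\{1,|\nabla f_\lambda|\}} .
$$
Then $|X|\le1$ and $|\nabla X|\le|\nabla^2f_\lambda|$. Almost everywhere on $\{f_\lambda=f\}$ we have $\nabla f_\lambda=\nabla f$, and hence $|X|=1$. Both estimates now follow from \eqref{trunc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Cover $B_r(o)$ by a bounded number of balls of radius $r/20$ with centers in $B_r(o)$. Their volumes are at most $C|B_r(o)|$. Since $\diam M\ge r$, each center is at distance $r/2$ from some point of $M$. Rescale so that $r/20=1$. Then $|\Ric|+|W^+|\le1$ and $|\Rm|\le C(|W^-|+1)$. It is therefore enough to prove that
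$$
\big|B_1\cap\{|W^-|>t\}\big|\le C\,t^{-1/2}\,|B_1|\qquad\text{for }t\ge1
$$
on a unit ball to which Lemma \ref{lem-field} applies. With $X$ as in that lemma, Proposition \ref{prop-vector} gives
$$
\big|B_1\cap\{|W^-|>t\}\big|\le\big|B_1\cap\{|X|<1\}\big|+\big|B_1\cap\{|X|^2|W^-|>t\}\big|\le C\Big(\frac1\lambda+\frac\lambda t\Big)|B_1| .
$$
The choice $\lambda=\sqrt t$ proves the estimate.

To see that the exponent is optimal, take a nonflat complete hyperk\"ahler four-manifold asymptotic to a flat half-cylinder $[0,\infty)\times T^3$; such manifolds exist by \cite{BM,Hein}. It has $\Ric=0$ and $W^+=0$, and $|B_r(o)|\le c_1r$ for large $r$. Moreover, $|\Rm|>c_2>0$ on some fixed ball. For $t=c_2r^2$ and $r$ large, the set in the theorem contains this ball. It thus fills a fraction at least $c_3/r=c_4\,t^{-1/2}$ of $B_r(o)$. Letting $r\to\infty$ rules out every exponent larger than $1/2$.
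\end{proof}

Reversing the orientation, we may assume a bound on $W^-$ in place of $W^+$. On a K\"ahler surface $|W^+|$ is a constant multiple of the absolute value of the scalar curvature, so there a bound on $|\Ric|$ is all that is needed. Integrating the distribution function, we obtain in particular the following.

\begin{cor}
Let $(M^4,g)$ be a complete Einstein manifold with $\Ric=\Lambda g$ which is K\"ahler, self-dual or anti-self-dual. If $0<r\le\diam M$ and $|\Lambda|r^2\le1$, then for all $o\in M$ and $p\in(0,\frac12)$,
$$
\fint_{B_r(o)}|\Rm|^p\ \le\ C_p\,r^{-2p}.
$$
\end{cor}

\begin{rem}
Theorem \ref{four} is special to dimension four. For $n\ge5$, the product of $\R^{n-4}$ with a small Ricci-flat K3 surface has curvature that is large on most of the unit ball.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AKL} M.~T. Anderson, P.~B. Kronheimer and C.~LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. \textbf{125} (1989).

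\bibitem{BM} O.~Biquard and V.~Minerbe, \emph{A Kummer construction for gravitational instantons}, Comm. Math. Phys. \textbf{308} (2011).

\bibitem{Bus} P.~Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982).

\bibitem{CCT} J.~Cao, L.-J. Cheng and A.~Thalmaier, \emph{Hessian heat kernel estimates and Calder\'on--Zygmund inequalities on complete Riemannian manifolds}, arXiv preprint (2021).

\bibitem{CM} G.~Catino and P.~Mastrolia, \emph{Bochner type formulas for the Weyl tensor on four dimensional Einstein manifolds}, arXiv preprint (2016).

\bibitem{CC96} J.~Cheeger and T.~H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996).

\bibitem{CC97} J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997).

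\bibitem{CC00} J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. \textbf{54} (2000).

\bibitem{CJN} J.~Cheeger, W.~Jiang and A.~Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. \textbf{193} (2021).

\bibitem{CN13} J.~Cheeger and A.~Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. \textbf{191} (2013).

\bibitem{CN15} J.~Cheeger and A.~Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem{CT} J.~Cheeger and G.~Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem{Col96} T.~H. Colding, \emph{Shape of manifolds with positive Ricci curvature}, Invent. Math. \textbf{124} (1996).

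\bibitem{Col97} T.~H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. \textbf{145} (1997).

\bibitem{Der} A.~Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983).

\bibitem{Gig} N.~Gigli, \emph{Riemann curvature tensor on RCD spaces and possible applications}, C. R. Math. Acad. Sci. Paris \textbf{357} (2019).

\bibitem{GS} B.~Gustafsson and M.~Sakai, \emph{Properties of some balayage operators, with applications to quadrature domains and moving boundary problems}, Nonlinear Anal. \textbf{22} (1994).

\bibitem{Hein} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{JN} W.~Jiang and A.~Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021).

\bibitem{LY} P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

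\bibitem{Nab} A.~Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA \textbf{16} (2020).

\bibitem{OSS} Y.~Ouyang, D.~Spector and C.~B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform}, preprint (2026).

\bibitem{Pet} A.~Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. \textbf{20} (2009).

\bibitem{SZ} S.~Sun and R.~Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. \textbf{233} (2024).

\bibitem{Yau} S.-T. Yau, \emph{Open problems in geometry}, in: Chern, a Great Geometer of the Twentieth Century, International Press, 1992.

\end{thebibliography}

\end{document}
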